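\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,dsfont}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\one}{\mathds{1}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\K}{{\rm K}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Stab}{{\rm Stab}^\dagger}
\newcommand{\ord}{{\rm ord}}
\newcommand{\dv}{{\rm div}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\kc}{\mathcal{C}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kf}{\mathcal{F}}
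\newcommand{\kg}{\mathcal{G}}
\newcommand{\kh}{\mathcal{H}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kq}{\mathcal{Q}}
\newcommand{\kv}{\mathcal{V}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\cong}{\simeq}

\begin{document}
\title[Motives of moduli spaces with $p$-local coefficients]{Motives of moduli spaces on K3 surfaces with $p$-local coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
Let $M$ be a smooth projective moduli space of stable sheaves or complexes on a complex projective K3 surface $S$, of dimension $2n$ and with Mukai vector $v$. We prove that the Chow motives of $M$ and of the Hilbert scheme $S^{[n]}$ are isomorphic with coefficients in $\ZZ_{(p)}$ if and only if $p$ does not divide the divisibility of $v$. The same holds on $(S,\alpha)$ for a Brauer class of order prime to $p$. In particular, a fine moduli space has the motive of $S^{[n]}$ at every prime. Its integral motive is then a direct summand of a sum of copies of $\hh(S^{[n]})$, and its Chow groups have the same torsion as those of $S^{[n]}$.
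\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a smooth projective moduli space of stable objects on a twisted K3 surface $(S,\alpha)$, of dimension $2n$. B\"ulles \cite[Thm.\ 0.1]{Bu} showed that the rational Chow motive of $M$ is a direct summand of a sum of Tate twists of motives $\hh(S^k)$ with $k\leq 2n$; see \cite{FFZ} for extensions. One would like to know which summand it is, and which denominators are needed.

The natural candidate is the motive of $S^{[n]}$, which was computed rationally by de Cataldo and Migliorini \cite{dCM}. With rational coefficients, $M$ and $S^{[n]}$ have the same Chow motive if $n=1$ \cite{Hu,FuV}, and for $\alpha=1$ they have the same birational motive \cite{Vi}. Maulik, Shen and Yin \cite[Thm.\ 0.7, 0.8]{MSY} proved for $\alpha=1$ that the homological motives agree. They lifted this to rational Chow motives in Picard rank one, assuming the Franchetta property for powers of K3 surfaces.

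We prove the isomorphism unconditionally and determine at which primes it holds. For a Mukai vector $v$, let $\dv(v)$ be the greatest common divisor of the numbers $\langle v,v(E)\rangle$ with $E\in\Db(S,\alpha)$. The moduli space is fine if $\dv(v)=1$.

\begin{thm}\label{thm:main1}
Let $S$ be a complex projective K3 surface, $\alpha\in{\rm Br}(S)$, and $v$ a primitive Mukai vector with $v^2=2n-2\geq0$. Let $M$ be the moduli space of
\begin{itemize}
\item Gieseker stable $\alpha$-twisted sheaves of class $v$, for a generic polarization, or
\item $\sigma$-stable objects of class $v$ in $\Db(S,\alpha)$, for a generic $\sigma\in\Stab(S,\alpha)$.
\end{itemize}
Let $p$ be a prime not dividing $\ord(\alpha)$. Then
\[\hh(M)_{\ZZ_{(p)}}\cong\hh(S^{[n]})_{\ZZ_{(p)}}\quad\text{if and only if}\quad p\nmid\dv(v).\]
\end{thm}

No condition relates $p$ to $n$, and $p=2$ is allowed. The Chow groups are not taken modulo torsion.

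\begin{cor}\label{cor:main}
Let $M$ be as above and put $d=\ord(\alpha)\dv(v)$.
\begin{enumerate}
\item Over $\ZZ[1/d]$, each of the motives $\hh(M)$ and $\hh(S^{[n]})$ is a direct summand of a finite sum of copies of the other.
\item Over $\ZZ[1/(n!\,d)]$, the motive $\hh(M)$ is a direct summand of a finite sum of motives $\hh(S^k)\otimes\LL^{n-k}$ with $1\leq k\leq n$.
\item If $d=1$, then the groups $\CH^i(-)_{\rm tors}$, $\CH^i(-)/m$ for $m\geq1$, and the group of integral Hodge classes of degree $2i$ modulo algebraic classes are isomorphic for $M$ and $S^{[n]}$. In particular, the integral Hodge conjecture holds for $M$ if and only if it holds for $S^{[n]}$.
\end{enumerate}
\end{cor}

The bound $k\leq n$ is optimal, since $H^{2n,0}(M)\neq0$. For $d=1$, the local isomorphisms need not come from a single isomorphism over $\ZZ$: this fails for $n=1$, see Example~\ref{ex:FM}, and we leave it open for $n\geq2$. We do not treat abelian surfaces, which are also covered in \cite{Bu}.

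The main step is a multiplicative statement, in which the surface may change.

\begin{thm}\label{thm:main2}
In the situation of Theorem~\ref{thm:main1}, assume $p\nmid\dv(v)$. There is a projective K3 surface $S'$ such that, over $\ZZ_{(p)}$, one has $\hh(S')\cong\hh(S)$ and an isomorphism of algebra objects $\hh(M)\cong\hh(S'^{[n]})$.
\end{thm}

As in \cite{Bu}, we start from Markman's formula for the diagonal \cite{Ma1}. It reduces Theorem~\ref{thm:main2} to a comparison of integrals of tautological classes, with values in Chow groups. In cohomology such comparisons follow from Markman's monodromy results, see \cite{Ob}. Here they are obtained from three algebraic operations: crossing a wall, changing the Brauer class for sheaves of rank zero, and forming extensions by a fixed object. The idea of linking K3 surfaces by a chain of twisted equivalences is due to Huybrechts \cite{Hu}. In Section~\ref{sec:Hilb} we return from $S'^{[n]}$ to $S^{[n]}$, using a filtration which replaces the decomposition of \cite{dCM} at small primes. For surfaces whose integral motive is of Tate type, the integral motive of the Hilbert scheme was studied by Totaro \cite[Thm.\ 4.1]{To}.

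\subsection*{Notations and Conventions}
The ground field is $\CC$. We fix a prime $p$ and put $R=\ZZ_{(p)}$. Unless stated otherwise, Chow groups $\CH^*(X)$, Grothendieck groups $\K(X)$ and motives $\hh(X)$ have coefficients in $R$. We write $\int_M$ for the pushforward along $M\times X\to X$, and $e=(0,0,1)$ for the Mukai vector of a point. A \emph{primitive pair} in a lattice is a basis of a primitive sublattice of rank two.

\section{Preliminaries}

\subsection{Twisted sheaves}
Binomial coefficients of elements of $R$ lie in $R$. Hence $c(tx)=c(x)^t$ extends the Chern classes to $\K(X)$, every $L\in\Pic(X)\otimes R$ defines a unit of $\K(X)$, and the usual formula for $c_i(x\cdot L)$ holds.

Let $\kx\to X$ be a $\mu_m$-gerbe over a smooth projective variety, with $p\nmid m$. Period and index have the same prime factors, so there is a twisted K-class $x$ of rank one. The class $\lambda=x\cdot(x^m)^{-1/m}$ is the unique twisted class of rank one with $\lambda^m=1$. We identify twisted K-theory with $\K(X)$ by multiplying with $\lambda^{-1}$. This respects products, duals, pullback and pushforward. The gerbe is split by an alteration of degree prime to $p$, on which $\lambda$ becomes $1$. So identities between Chern classes on $\kx$ also hold on $X$.

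A \emph{twisted K3 surface} will be a pair $(S,B)$ with $B\in H^2(S,R)$. It determines a $\mu_m$-gerbe with $p\nmid m$, and every Brauer class $\alpha$ of order prime to $p$ arises in this way. Mukai vectors are computed after the above identification. With the appropriate sign convention for $B$, the Mukai vectors of objects of $\Db(S,\alpha)$ form the lattice $N$ of Hodge classes in
\[\Lambda=\exp(-B)\,\widetilde H(S,\ZZ)\subseteq\widetilde H(S,R),\]
and equivalences induce Hodge isometries of the lattices $\Lambda$, see \cite{HS}. Note that $N_R=R\oplus\NS(S)_R\oplus R$. We call $v\in N$ \emph{admissible} if it is primitive, $v^2>0$ and $p\nmid\dv(v)$.

\subsection{Stability conditions}\label{subsec:stab}
We use the following facts from \cite{Yo}, \cite[Sec.\ 6, 7]{BM1} and \cite[Sec.\ 2, 3]{BM2}. Let $v$ be primitive with $v^2\geq0$ and $\sigma\in\Stab$ generic. Then $M_\sigma(v)$ is a smooth projective variety of dimension $v^2+2$. Its second cohomology is $v^\perp\subseteq\Lambda$, resp.\ $v^\perp/v$ if $v^2=0$. If $v$ has positive rank, or rank zero and effective first Chern class, then the moduli spaces for generic twisted Gieseker stability are among the $M_\sigma(v)$. If $v^2=0$, then $M_\sigma(v)$ is a K3 surface with a Brauer class of order $\dv(v)$, and the universal family defines an equivalence which respects $\Stab$.

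Let $\kh\subseteq N$ be a primitive sublattice of signature $(1,1)$. Consider $\sigma_0\in\Stab$ for which $\kh$ consists of exactly the classes with central charge on some real line. The $\sigma_0$-semistable objects of a fixed phase on this line form an abelian category $\ka$ of finite length. Their mass extends to a linear form on $\kh$. A very general point of a wall for an admissible vector is of this kind. Conversely, such a $\sigma_0$ exists for any $\kh$, with mass positive on a prescribed component of the positive cone. Indeed, take $Z=\langle x+iy,-\rangle$ with $y$ very general in that component and $x\in\kh^\perp_\RR$ very general and positive. For one sign of $x$, this is the central charge of a point of $\Stab$, see \cite[Thm.\ 1.1]{Br} and \cite[Sec.\ 2]{BM2}.

By \cite[Thm.\ 5.7]{BM2}, a primitive $x\in\kh$ of positive square and mass is the class of a $\sigma_0$-stable object, unless $\langle x,y\rangle=1$ for an isotropic $y\in\kh$, or $\langle x,s\rangle<0$ for a spherical $s\in\kh$ of positive mass.

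\begin{lem}\label{lem:stable}
\begin{enumerate}
\item There is an open cone in $\kh_\RR$ in which every primitive class of large mass is represented by a $\sigma_0$-stable $G\in\ka$ with $\langle v(G),v(E)\rangle>0$ for all $0\neq E\in\ka$.
\item For $u\in N$ of rank $r>0$, there is a slope stable twisted sheaf with the same rank and first Chern class as $u$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The mass is $\langle z,-\rangle$ for a positive vector $z$ orthogonal to no spherical class. The hyperplanes $s^\perp$ are locally finite in the positive cone, so the criterion applies in a small cone around $z$.

(2) We may assume $r\geq2$. Take the geometric stability condition given by $c_1(u)/r$ and a large, very general ample class. Here $\kh$ is the saturation of $\ZZ u+\ZZ e$. The stable objects of phase one are skyscraper sheaves and shifts of slope stable bundles. The lattice $\kh$ has finitely many spherical classes, and those of positive mass pair positively with $e$. So the criterion applies to a primitive class $ke-u$ with $k\gg0$.
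\end{proof}

\subsection{Tautological integrals}
For $\kf\in\K(X\times S)$ and $\ke\in\K(Y\times S)$, let $[\kf,\ke]\in\K(Y\times X)$ be the pushforward of $\kf^\vee\cdot\ke$. By Serre duality, $[\ke,\kf]=[\kf,\ke]^\vee$. A \emph{tautological expression} with parameters in a smooth projective variety $X$ is a polynomial $f$ over $\CH^*(X)$ in symbols $c_i[\kf,-]$ with $\kf\in\K(X\times S)$. It has a value $f(\ke)\in\CH^*(Y\times X)$.

Let $v$ be admissible and $M=M_\sigma(v)$, of dimension $2n$. As $p\nmid\dv(v)$, a universal family exists on a $\mu_m$-gerbe over $M$ with $p\nmid m$. It gives a class $\ke\in\K(M\times S)$, unique up to $\Pic(M)\otimes R$. Choose $a\in\K(S)$ with $\chi(a,v)=1$ and put
\[\ke^a=\ke\cdot\det[a,\ke]^{-1},\qquad\langle f\rangle_v=\int_Mf(\ke^a)\in\CH^*(X).\]
Observe that $f(\ke^a)$ is itself a tautological expression in $\ke$. So the choice of $a$ is irrelevant in statements about all $f$. Markman's computation \cite[Thm.\ 1, Lem.\ 4]{Ma1}, which involves no denominators and applies to twisted families and stable complexes (cf.\ \cite{Bu,MZ}), gives
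\begin{equation}\label{eq:diag}
c_{2n-1}(-[\ke,\ke])=0,\qquad c_{2n}(-[\ke,\ke])=[\Delta_M]\quad\text{in }\CH^*(M\times M).
\end{equation}
The class $-[\ke,\ke]$ has rank $2n-2$. Hence \eqref{eq:diag} is unaffected by twisting with $\Pic(M)\otimes R$.

By an \emph{isogeny} $g$ from $(S,B)$ to $(S',B')$ we mean a finite composition of the following steps.
\begin{itemize}
\item[(E)] Shift, or pass to the twisted K3 surface $M_\sigma(y)$, where $y\in N$ is primitive isotropic and $p\nmid\dv(y)$. The vector $y$ becomes the new point class.
\item[(T)] Replace $B$ by $B+b$ with $b\in T(S)\otimes R$, where $T(S)$ is the transcendental lattice. This step acts as the identity on $\K(X\times S)$.
\end{itemize}
An isogeny is given by a kernel in $\K(S\times S')$ which is invertible under convolution, and $[g\kf,g\ke]=[\kf,\ke]$. It acts on tautological expressions through the classes $\kf$. We use it to identify $\widetilde H(S',R)$ with $\widetilde H(S,R)$. Then (E) preserves $\Lambda$, whereas (T) replaces it by $\exp(-b)\Lambda$. If $v$ is admissible in both $N$ and $N'$, we say that $g$ \emph{preserves integrals at $v$} if $\langle f\rangle_v=\langle gf\rangle_{gv}$ for all $f$, with normalizations $a$ and $ga$. By Proposition~\ref{prop:wall} below, the stability conditions play no role.

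\begin{lem}\label{lem:criterion}
If $g$ preserves integrals at $v$, then the motives of the moduli spaces $M$ and $M'$ on the two sides are isomorphic as algebra objects.
\end{lem}
\begin{proof}
Let $\ke$ and $\ke'$ be the normalized universal classes, the second transported to $M'\times S$ by $g^{-1}$. Put $\Gamma=c_{2n}(-[\ke',\ke])\in\CH^{2n}(M\times M')$. The assumption, for parameters in $M'\times X$, and \eqref{eq:diag} give $\Gamma_*f(\ke)=f(\ke')$ for all $f$. In the same way, ${}^t\Gamma_*f(\ke')=f(\ke)$. The diagonals are tautological, so $\Gamma$ and ${}^t\Gamma$ are mutually inverse. The small diagonal $\Delta_{12}\cdot\Delta_{13}$ is tautological in each of its three factors. Applying $\Gamma$ to one factor at a time turns it into the small diagonal of $M'$.
\end{proof}

\begin{lem}\label{lem:surfaces}
Let $g$ be an isogeny such that $ge\in R^\times e'$ or $\langle ge,e'\rangle\in R^\times$. Then $\hh(S)\cong\hh(S')$.
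\end{lem}
\begin{proof}
In the second case, take $y\in\K(S')$ with Mukai vector $ge-e'$ and compose the kernel of $g$ with the involution $\ko_\Delta-\frac{2}{\chi(y,y)}\,y^\vee\boxtimes y$, which exchanges $ge$ and $e'$. In both cases we obtain an invertible kernel whose action on cohomology preserves $H^4$, and hence its orthogonal $H^{\geq2}$. This kernel and its inverse thus have trivial rank and determinant, so they lie in the step $F^2$ of the topological filtration. Their images in $F^2/F^3=\CH^2$ are mutually inverse correspondences.
\end{proof}

\section{Motives of moduli spaces of stable objects}

\subsection{Wall-crossing}
We combine Mochizuki's flags \cite{Mo} with the master space of Thaddeus \cite{Th}. That an additional cosection kills the correction terms is familiar from reduced enumerative theories, see e.g.\ \cite{Tho}. The point here is to avoid denominators.

\begin{prop}\label{prop:wall}
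For admissible $w$, the integrals $\langle f\rangle_w$ do not depend on the generic stability condition. In particular, the steps \emph{(E)} preserve integrals at every admissible vector.
\end{prop}
\begin{proof}
Let $\sigma_\pm$ lie on the two sides of a wall, with $\sigma_0$, $\kh$ and $\ka$ as in Section~\ref{subsec:stab}. The stack $\mathfrak M(x)$ of objects of $\ka$ of class $x$ has a proper good moduli space $\overline M(x)$, see \cite[Sec.\ 7]{AHLH}.

\smallskip\noindent\emph{Step 1: $\overline M(w)$ is projective} (compare the general criterion in \cite{NTT}).
Let $w_i$ run through the classes of stable factors of objects of class $w$, and let $Z_i\subseteq\overline M(w_i)$ be the closure of the stable locus. Choose $G_i$ as in Lemma~\ref{lem:stable} such that $x_i=w_i+v(G_i)$ is primitive, of positive square and not proportional to $w_i$. Move $\sigma_0$ slightly along the wall to a rational point, without changing the semistable objects of these finitely many classes.

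A multiple of the Bayer--Macr\`i class is then a line bundle $\ell=\det[y,-]$ with $y\in\kh^\perp$. Stabilizers act trivially on it, so it descends to the good moduli spaces. On $M_{\sigma_+}(x_i)$ it is semiample and contracts exactly the curves of S-equivalent objects \cite[Thm.\ 1.4]{BM1}, \cite[Thm.\ 2.19]{BM2}. Hence $\ell$ is ample on the image of $M_{\sigma_+}(x_i)$ in $\overline M(x_i)$. The finite map $Z_i\to\overline M(x_i)$, $E\mapsto E\oplus G_i$, lands in this image, because for stable $E$ a non-split extension of $E$ and $G_i$ in the right order is $\sigma_+$-stable. So $\ell$ is ample on $Z_i$. Direct sum defines a finite surjection from a union of products of the $Z_i$ onto $\overline M(w)$, and thus $\ell$ is ample on $\overline M(w)$.

\smallskip\noindent\emph{Step 2: flags.}
Choose $G$ as in Lemma~\ref{lem:stable}, of mass greater than that of $w$. Then $V(E)=\Ext^1(G,E)$ is exact and faithful on subquotients of objects of class $w$. It defines a bundle of some rank $k$ on $\mathfrak M(w)$. Its frame bundle $U$ is an algebraic space, and hence affine over $\overline M(w)$. The stack $[U\times{\rm Fl}_k/{\rm PGL}_k]$ parametrizes objects $E$ with a full flag $V_\bullet$ in $V(E)$. It carries the universal family $\ke\otimes V_1^{-1}$.

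Let $\theta$ be an integral linear form on $\kh$ with $\theta(w)=0$, such that $\sigma_\pm$-stability means $\pm\theta(E')<0$ for all proper non-zero subobjects. Choose generic rational numbers $\eta_1>\dots>\eta_k$ with sum zero. For $E'\subseteq E$, let $I(E')$ be the set of indices at which $V(E')\cap V_\bullet$ jumps. Call $(E,V_\bullet)$ \emph{$t$-semistable} if
\[t\,\theta(E')+\sum_{i\in I(E')}\eta_i\leq0\quad\text{for all }E'\subseteq E.\]
One-parameter subgroups with a limit in $U$ correspond to filtrations in $\ka$. So by the Hilbert--Mumford criterion this is GIT semistability over $\overline M(w)$, and the quotients $Y_t$ are projective. For $\pm t\gg0$, the quotient is the flag bundle over $M_{\sigma_\pm}(w)$. Put
\[\gamma=f(\ke^a)\cdot\prod_{i=1}^k\bigl(c_1[a,\ke]-c_1(V_i/V_{i-1})\bigr)^{k-i}.\]
The product has degree one on the fibres of the flag bundle. Hence for $\pm t\gg0$, the class $\int_{Y_t}\gamma$ is $\langle f\rangle_w$ computed with $\sigma_\pm$.

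There are finitely many critical values of $t$. As $w$ is primitive and $\eta$ is generic, at each of them equality occurs for proper non-zero $E'$ only if $I(E')$ is one fixed set $I$ or its complement. So a strictly polystable point is a sum $E_1\oplus E_2$ of two stable flagged objects and has stabilizer $\Gm$. All other semistable points have trivial stabilizer, since unit groups of algebras are connected.

\smallskip\noindent\emph{Step 3: localization.}
We use the reduced obstruction theory of $\mathfrak M(w)$, whose obstruction space is the trace-free part $\Ext^2(E,E)_0$, see \cite{STV} and \cite{HL}. It induces obstruction theories on all spaces considered here. We claim that $\int_{[Y_t]^\vir}\gamma$ takes the same value on the quotients $Y_\pm$ on the two sides of a critical value.

Choose $i\in I$, $j\notin I$ and put $L=(V_i/V_{i-1})\otimes(V_j/V_{j-1})^{-1}$. This line bundle has weight one on the non-trivial stabilizers. Let $\MM$ be the master space, i.e.\ the GIT quotient of $\PP(\ko\oplus L)$ for a small perturbation of the critical linearization. It is a projective scheme with a $\Gm$-action. The fixed locus consists of $Y_+$, $Y_-$ and the locus $F$ of sums $E_1\oplus E_2$, and the action is free elsewhere. The virtual normal bundles have weights $\pm1$. Along $Y_\pm$ they are line bundles of opposite weights.

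Let $z$ be the equivariant parameter. The virtual localization formula holds for $\MM$ after inverting only $z$, as the proof in \cite[Sec.\ 3]{CKL} shows. Indeed, $z$ is nilpotent on the free locus, so $[\MM]^\vir=\iota_*\xi$ for a class $\xi$ on the fixed locus $\MM^{\Gm}$. Resolve the virtual normal bundle by $N_0\to N_1$ with weights $\pm1$. The virtual pullback to $\MM^{\Gm}$ gives $c_{\rm top}(N_0)\cap\xi=c_{\rm top}(N_1)\cap[\MM^{\Gm}]^\vir$, and $c_{\rm top}(N_0)$ is a unit once $z$ is.

On $F$, the map $\Ext^2(E,E)_0\to\CC$, $x\mapsto{\rm tr}(x\circ{\rm id}_{E_1})$, is an invariant cosection. It is surjective by Serre duality, as ${\rm id}_{E_1}$ is not a scalar. By \cite{KL}, the cone defining $[F]^\vir$ is supported in the kernel of this cosection, so $[F]^\vir=0$. Finally, $\int_{[\MM]^\vir}\gamma$ is a polynomial in $z$. The vanishing of its coefficient of $z^{-1}$ is the claim.
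\end{proof}

\subsection{Sheaves of rank zero}
A step (T) does not change $N\cap e^\perp$. On moduli spaces of sheaves of rank zero it acts as a Tate--Shafarevich twist, cf.\ \cite{HM}.

\begin{prop}\label{prop:twist}
A step \emph{(T)} preserves integrals at every admissible $w$ of rank zero.
\end{prop}
\begin{proof}
After a shift, $w=(0,\beta,\chi)$ with $\beta$ effective. By Proposition~\ref{prop:wall}, we may work with the moduli spaces $M$ and $M'$ of sheaves for the same generic twisted Gieseker stability. The Fitting support maps both to $\Pi=|\beta|$. Let $q\colon\kc\to\Pi$ be the universal curve, and choose $m$ prime to $p$ with $mB$ and $mb$ integral.

The class of $mb$ in $H^2(S,\mu_m)$ has degree zero on every curve. By proper base change, its gerbe is trivial on $\kc$, \'etale locally over $\Pi$. The trivializations form a torsor under $J=R^1q_*\mu_m$, an \'etale group space of finite type over $\Pi$. A trivialization identifies the two kinds of twisted sheaves on the curves. It preserves the Mukai vectors of all subsheaves, and hence stability. Thus $J$ acts on $M$, and $M'$ is the twist of $M$ by this torsor. We obtain \'etale maps
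\[M\longrightarrow\kx=[M/J]\cong[M'/J]\longleftarrow M'.\]
Here $\kx$ is a smooth, possibly non-separated Deligne--Mumford stack of finite type with stabilizers of order prime to $p$. \'Etale locally over $\Pi$, the spaces $M$ and $M'$ are isomorphic over $\kx$.

\smallskip
We first show that $f(\ke^a)$ and $f(\ke'^a)$ come from the same polynomial in Chern classes of coherent sheaves on $\kx\times X$. For the Adams operation $\psi^m$ we have $c_i(\psi^mx)=m^ic_i(x)$, so it suffices to treat $\psi^m[\kf,\ke^a]$. The Adams--Riemann--Roch theorem holds over $\ZZ[1/m]$. It gives $\psi^m[\kf,\ke]=[\kf_1,\psi^m\ke]$ for a class $\kf_1$ depending only on $\kf$. Moreover, $\psi^m\lambda=1$, and $\psi^m\ke$ is the alternating sum of the derived Schur functors of the universal sheaf for the hooks $(m-i,1^i)$.

The cohomology sheaves of these Schur functors are untwisted along $S$ and supported on $\kc$. Trivializations of the gerbe and $\mu_m$-torsors extend uniquely to the infinitesimal neighbourhoods of $\kc$, and twisting by them leaves $m$-th tensor powers canonically unchanged. Hence every sheaf built from these cohomology sheaves and sheaves on $X\times S$, by tensor operations and direct images along $S$, descends to $\kx\times X$ if scalars act trivially on it. The result is the same for $M$ and $M'$. This also accounts for the normalization. With $x=[a,\ke]$ and $k$ prime to $p$ and sufficiently divisible,
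\[\ke^a=(\ke\cdot x^\vee)\cdot\bigl((x^\vee)^k\cdot\det(kx)\bigr)^{-1/k},\]
where scalars act trivially on both brackets and the root is a finite binomial series.

\smallskip
Next, such a polynomial is represented by an $R$-linear combination of integral closed substacks of $\kx\times X$, simultaneously on $M\times X$ and $M'\times X$. By induction on the number of factors, it suffices to represent $c_i(A)\cap[Z]$ for a perfect complex $A$ and an integral substack $Z$. Blow up the determinantal ideals of the differentials of $A|_Z$. The differentials then have a Smith normal form locally, so the cohomology sheaves are filtered by vector bundles on the blow-up and on Cartier divisors in it. Riemann--Roch without denominators \cite[Sec.\ 15.3]{Ful} and the splitting principle reduce us to the first Chern class of a line bundle on an integral stack projective over $Z$. A power prime to $p$ of this line bundle has a non-zero rational section, and we take its divisor. All these constructions commute with \'etale pullback.

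Finally, pull back the resulting cycle to $M\times X$ and to $M'\times X$, and push it forward to $\Pi\times X$. The two pushforwards agree as cycles \'etale locally over $\Pi$, so they are equal. Now push forward to $X$.
\end{proof}

\subsection{Extensions by a fixed object}
The following correspondence is of the type used in Brill--Noether theory on K3 surfaces \cite{Ma2}. The stability argument is that of \cite[Lem.\ 9.3]{BM2}.

Let $u$, $v$ and $w=u+v$ be admissible. Assume that $(u,v)$ is a primitive pair spanning a lattice $\kh$ of signature $(1,1)$, and that $k=\langle u,v\rangle>0$. Let $\chi(a,v)=1$ and let $x\in\K(S)$ have Mukai vector $u$. Given $f$, we define a tautological expression $f_x$ in a family $\kq$ of class $w$. Put $\kg=\kq(\eta)-x$, where $\eta$ is the first Chern class of a formal line bundle, and set
\[\sum_jf_j(\kq)\,\eta^j=(-c_1[a,\kg])^{k-1}f(\kg^a),\qquad f_x(\kq)=\sum_jf_j(\kq)\,c_{j+1+\langle u,w\rangle}(-[x,\kq]).\]
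For an isogeny $g$, we have $g(f_x)=(gf)_{gx}$.

\begin{prop}\label{prop:ext}
If $x$ is the class of an object which is stable for some generic stability condition, then $\langle f\rangle_v=\langle f_x\rangle_w$.
\end{prop}
\begin{proof}
Choose $\sigma_0$ and $\ka$ for $\kh$ such that $u$ and $v$ have positive mass. Take a generic $\sigma$ nearby with phases $\phi(u)<\phi(w)<\phi(v)$. Assume first that $x=[V]$ with $V\in M_\sigma(u)$. We consider exact sequences
\[0\longrightarrow V\longrightarrow Q\longrightarrow E\longrightarrow0\]
in $\ka$, with $Q$ of class $w$. Both $(u,w)$ and $(w,v)$ are bases of $\kh$. A class whose phase lies between those of one of these pairs is thus a non-negative integral combination of the pair.

Suppose that $E$ is $\sigma$-stable and the sequence does not split. A stable proper subobject $Q'\subset Q$ of phase at least $\phi(w)$ maps non-trivially to $E$, so its phase is at most $\phi(v)$. Its mass is less than that of $w$, so its class is a multiple of $v$. Then $Q'\cong E$ splits the sequence. Hence $Q$ is stable.

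Conversely, let $Q$ be stable and $V\to Q$ non-zero. The image has phase in $[\phi(u),\phi(w)]$ and mass at most that of $u$, so the map is injective. A stable quotient of the cokernel $E$ of phase at most $\phi(v)$ has phase greater than $\phi(w)$ and mass at most that of $v$, so it equals $E$. Hence $E$ is stable.

Taking cones in families, we see that one projective scheme $P$ parametrizes both the lines in $\Hom(V,Q)$, for $Q\in M_\sigma(w)$, and the lines in $\Ext^1(E,V)$, for $E\in M_\sigma(v)$. Let $\eta$ and $\xi$ be the two hyperplane classes, taken with respect to the normalized universal classes $\kq$ and $\ke$. On $P\times S$ we have $\kg=\kq(\eta)-x=\ke(-\xi)$. Thus $\xi=-c_1[a,\kg]$ and $\ke=\kg^a$.

By stability, $\RHom(V,Q)$ and $\RHom(E,V)[1]$ lie in degrees $0$ and $1$. Represent either family by a map $A_0\to A_1$ of twisted bundles. Then $P$ is the zero scheme of a section of $A_1(1)$ on $\PP(A_0)$. The resulting virtual class, multiplied by the $j$-th power of the hyperplane class, pushes forward to $c_{j+1+\rk(A_1-A_0)}(A_1-A_0)$. In both descriptions the virtual tangent bundle has class $1-\RHom(\kg,\kq(\eta))$. By Siebert's formula \cite{Si}, cf.\ \cite[Ex.\ 4.2.6]{Ful}, the virtual class depends only on $P$ and this class. Pushing forward in the two ways gives
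\[\langle f\rangle_v=\int_{[P]^\vir}\xi^{k-1}f(\ke)=\langle f_x\rangle_w.\]

Now let $x=[V]$ with $V\in M_\tau(u)$ for any generic $\tau$. For the universal class $\kv$ of a moduli space of class $u$, consider
\[\int_{M(u)}c_{u^2+2}(-[x,\kv])\cdot\int_{M_\sigma(w)}f_{\kv}(\kq).\]
The integrand is tautological in $\kv$, with parameters in $M_\sigma(w)\times X$. So by Proposition~\ref{prop:wall}, the result is the same for $M_\tau(u)$ and $M_\sigma(u)$. On $M_\tau(u)$, the first factor is the class of the point $V$ by \eqref{eq:diag}, and we get $\langle f_x\rangle_w$. On $M_\sigma(u)$, it is a zero-cycle of degree one, and we get $\langle f\rangle_v$ by the first case.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $g$ be an isogeny such that $ge$ is a positive multiple of $e'$. Let $v$ be admissible in $N$ and $N'$, of positive rank $r$ prime to $p$. Let $w_0\in e^\perp$ be such that $(v,w_0)$ is a primitive pair in $N$ and $N'$, and let $D$ be a positive integer prime to $p$. Assume that $g$ preserves integrals at all
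\[w=(0,\beta,\chi)\in w_0+D(N\cap e^\perp)\]
which are admissible in $N$ and $N'$ and satisfy $\chi\in R^\times$. Then $g$ preserves integrals at $v$.
\end{prop}
\begin{proof}
Enlarge $D$ so that it is divisible by $r$ and by the primes at which $N$ and $N'$ differ, and so that $DN\subseteq\ell N'$ for each prime $\ell\mid D$. Choose $h\in N\cap e^\perp$ with ample first Chern class, and consider $w=w_0+D(mh+je)$ with $m$ large and sufficiently divisible. If $w$ is primitive in $N$, then $(v,w)$ is a primitive pair in both lattices. This holds at $\ell\mid D$ by congruence, and at the other primes because they do not divide $r$.

Primitivity of $w$ and the condition $\chi\in R^\times$ are ensured by a congruence on $j$ with modulus $O(m)$. On the other hand, $w^2$ is independent of $j$ and grows like $m^2$. So we can also arrange that $w^2/8\leq\langle v,w\rangle\leq w^2/4$. Put $u=w-v$. For $m\gg0$ we get
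\[u^2\geq w^2/2,\qquad\langle u,v\rangle>0,\qquad\langle v,w\rangle^2>v^2w^2.\]
The rank of $u$ is prime to $p$. Thus Proposition~\ref{prop:ext} applies on both surfaces. It remains to find stable objects of class $u$ on the two sides whose K-classes are $x$ and $gx$, for then
\[\langle f\rangle_v=\langle f_x\rangle_w=\langle(gf)_{gx}\rangle_{gw}=\langle gf\rangle_{gv}.\]

By Lemma~\ref{lem:stable}, there are slope stable twisted sheaves $F$ on $S$ and $F'$ on $S'$ with the rank and first Chern class of $v-w_0$. For suitable powers $L$ and $L'$ of two fixed line bundles,
\[-u=v(F\otimes L)-le=v(F'\otimes L')-l'e',\]
and $l,l'\to\infty$ with $m$, as $u^2$ does. Let $W\subset F\otimes L$ have colength $l$, with quotient supported at a fixed point. The class $z=[F'\otimes L']-g[W]$ is a zero-cycle of degree $l'$. It lies in a finitely generated $R$-submodule of $\K(S')$ independent of $m$, so it is supported on a fixed integral curve. The Jacobian of the normalization of this curve is divisible, and so by Riemann--Roch $z$ is effective for $l'\gg0$. Choose $W'\subset F'\otimes L'$ whose quotient has class $z$. Then $[W']=g[W]$. The sheaves $W$ and $W'$ are slope stable, also for nearby generic polarizations. Their shifts are the required objects.
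\end{proof}

\begin{cor}\label{cor:twist}
A step \emph{(T)} preserves integrals at every vector $v$ which is admissible in $N$ and $N'$ and has rank $r$ prime to $p$.
\end{cor}
\begin{proof}
After a shift, $r>0$. The lattice $N_0=N\cap e^\perp$ has rank at least two and is primitive in $N$ and $N'$. For each prime $\ell\mid r$, at most two lines of $N_0/\ell$ are spanned by $v$ in $N/\ell$ or in $N'/\ell$. Choose a primitive $w_0\in N_0$ avoiding these lines. Then $(v,w_0)$ is a primitive pair in both lattices, and we apply Propositions~\ref{prop:twist} and~\ref{prop:transfer}.
\end{proof}

\subsection{Reduction to rank one}
For $y$ isotropic and $x\perp y$, the Eichler transvection is
\[E(y,x)(z)=z+\langle z,y\rangle x-\langle z,x\rangle y-\tfrac12x^2\langle z,y\rangle y.\]
For example, $E(e,x)=\exp(-x)$. We normalize the spinor norm so that the reflection $s_x$ has norm $x^2/2$. The following facts are classical, see \cite{GHS}. On a rational quadratic space $(\QQ e+\QQ e^*)\oplus W$, with $e,e^*$ an isotropic basis of a hyperbolic plane, the $E(e,x)$ and $E(e^*,x)$ with $x\in W$ generate the group of isometries with trivial determinant and spinor norm. Isometries of $\Lambda$ have spinor norm $\pm1$, and they act transitively on the primitive vectors of a given square.

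\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Write $v=(r,c,s)$. If $p\mid r$, then $p\nmid\dv(v)$ gives a class $y\in\NS(S)$ with $\langle v,\exp(y)\rangle\in R^\times$. Apply (E) to the primitive multiple of $\exp(y)$ in $N$. By Lemma~\ref{lem:surfaces}, this does not change $\hh(S)$. So we may assume that $r$ is prime to $p$ and, after a shift, positive. If $n=1$, we take $S'=M$ and apply Lemma~\ref{lem:surfaces} again. From now on, $v$ is admissible.

\smallskip\noindent\emph{Step 1: a lattice in which $v$ has rank one.}
Let $H$ be primitive and ample. Choose $w_0=(0,H,\chi_0)\in N$ such that $(v,w_0)$ is a primitive pair and $\chi_0\in p(H^2)R$. This is possible because $\chi_0$ may be changed by any integer, and the first condition excludes at most one residue modulo each prime dividing $r$. The isotropic vector $e^*=\exp(\chi_0H/H^2)$ is orthogonal to $w_0$ and congruent to $(1,0,0)$ modulo $pN_R$.

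The lattice $H^\perp\subset H^2(S,\ZZ)$ contains a hyperbolic plane, hence a vector $b$ with $b^2=2r$. Let $\delta$ multiply $H^0$, $H^2$, $H^4$ by $r$, $1$, $r^{-1}$, and put
\[\gamma=\exp(c/r)\circ\delta\circ s_b,\qquad\Lambda'=\gamma\,\widetilde H(S,\ZZ).\]
Then $\Lambda'_R=\Lambda_R$, and
\[v=\gamma(1,0,1-n),\qquad w_0=\gamma(0,H,-\langle v,w_0\rangle),\qquad e/r=\gamma(e).\]
So $(v,w_0)$ is a primitive pair in $\Lambda'$ as well.

\smallskip\noindent\emph{Step 2: an isogeny leading to $\Lambda'$.}
The isometry $\gamma\exp(B)\colon\Lambda\to\Lambda'$ has spinor norm $r\cdot r$, which is trivial. Compose it with an isometry of $\Lambda$ so that it fixes $w_0$, and then with reflections in vectors of square $\pm2$ in $w_0^\perp\cap\Lambda$. We obtain an isometry $h$ with $h\Lambda=\Lambda'$ and $hw_0=w_0$, of trivial determinant and spinor norm. It is a product of transvections $E(e,x)$ and $E(e^*,x)$, where each $x$ is orthogonal to $e,e^*,w_0$ and either transcendental or algebraic.

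Let $\rho$ multiply $e$ by $4$ and $e^*$ by $1/4$, and fix their orthogonal complement. It is a product of transvections with $x\in T(S)_\QQ$. For algebraic $x$ we write
\[E(e,3x)=\bigl(E(e,x)^{-1}\rho\,E(e,x)\bigr)\rho^{-1},\]
and similarly for $e^*$. Thus $h$ is a word in transvections with transcendental $x$ and in their conjugates by transvections with algebraic $x$.

Replace every vector $x$ in this word by $tx$, for an integer $t$. At almost all primes, each letter preserves $\Lambda$ for every $t$. Choose $t$ close to $0$ at $p$ and close to $1$ at the remaining primes. The new word still maps $\Lambda$ to $\Lambda'$, as one checks prime by prime. We obtain lattices
\[\Lambda=\Lambda_0,\ \Lambda_1,\ \dots,\ \Lambda_k=\Lambda',\qquad\Lambda_i=E(e_i,b_i)\Lambda_{i-1},\]
with $b_i\in T(S)\otimes R$ and isotropic $e_i\in N_R\cap w_0^\perp$. Each $e_i$ is congruent to $e$ or to $e^*$ modulo $pN_R$, and in the first case we may assume $e_i=e$. Indeed, choose $b_0\in T(S)_\QQ$ non-isotropic. A suitable product of transvections in the direction of $b_0$ exchanges the lines $\QQ e$ and $\QQ e^*$. Conjugating by it, we can eliminate all $E(e^*,x)$ with algebraic $x$ from the word at the outset.

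All $\Lambda_i$ agree over $R$ and contain $w_0$ as a primitive vector. To pass from $\Lambda_{i-1}$ to $\Lambda_i$, apply (E) to the primitive multiple of $e_i$, which differs from $e_i$ by a unit of $R$. On the new surface, $E(e_i,b_i)$ is a step (T). At the end, apply (E) to $e/r\in\Lambda'$. This defines an isogeny $g$ to a twisted K3 surface $(S',B')$ with lattice $\Lambda'$ and point class $e'=e/r$. By Lemma~\ref{lem:surfaces}, $\hh(S)\cong\hh(S')$.

\smallskip\noindent\emph{Step 3: comparison of integrals.}
Let $D$ be prime to $p$ and sufficiently divisible. Every $w$ as in Proposition~\ref{prop:transfer} is then admissible in all $\Lambda_i$. As $\chi\in R^\times$, each $\langle w,e_i\rangle$ is zero or a unit of $R$. By Propositions~\ref{prop:wall} and~\ref{prop:twist} and Corollary~\ref{cor:twist}, every step of $g$ preserves integrals at $w$. By Proposition~\ref{prop:transfer}, $g$ preserves integrals at $v$.

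On $S'$, the vector $v$ has rank $-\langle v,e/r\rangle=1$. So the Brauer class is trivial and the Gieseker moduli space is $S'^{[n]}$. We conclude by Lemma~\ref{lem:criterion}.
\end{proof}

\section{Motives of Hilbert schemes}\label{sec:Hilb}

The remaining ingredient of Theorem~\ref{thm:main1} is the following.

\begin{prop}\label{prop:Hilb}
Let $S$ and $S'$ be projective K3 surfaces with $\hh(S)\cong\hh(S')$. Then $\hh(S^{[n]})\cong\hh(S'^{[n]})$ for all $n$.
\end{prop}

\subsection{The Hilbert--Chow morphism}
We work in the categories $\DM(X)=\DM_{\rm cdh}(X,R)$ of \cite{CD}, with their six operations and Betti realization \cite{Ay}. For any variety $X$, let $\hh(X)\in\DM(\CC)$ be the direct image of $\one_X$. This extends the fully faithful embedding of Chow motives. Call an object of $\DM(X)$ \emph{elementary} if it is an iterated extension of objects $q_!\one$ with $q\colon Z\to X$ quasi-finite and separated. Pullbacks and finite direct images of elementary objects are elementary.

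\begin{lem}\label{lem:elementary}
Let $\kg$ and $\kg'$ be elementary.
\begin{enumerate}
\item $\Hom(\kg,\kg'(-j)[i])=0$ for $j>0$ and all $i$.
\item Let $X$ be normal and connected. A morphism $\kg\to\one$ on a dense open subset extends uniquely to $X$. It is determined by its Betti realization at a general point.
\item A morphism $\kg\to\kg'$ is invertible if its Betti realization is.
\end{enumerate}
\end{lem}
\begin{proof}
After stratifying $Z$, we may assume that it is closed in some $X'$ \'etale over $X$. Then $\Hom(q_!\one,\one(-j)[i])=H^i_Z(X',R(-j))$. This vanishes for $j>0$. So (1) holds for $\kg'=\one$, by adjunction for finite direct images of $\one$, and by Zariski's main theorem in general.

Let $X$ be normal. Then $H^1_{\rm cdh}(X',R)=0$, so $H^i_Z(X',R)=0$ for $i\leq1$ if $Z$ is nowhere dense. The localization triangle gives the first part of (2). On the strata of a sufficiently fine smooth stratification, $\kg$ and $\kg'$ are sums of direct images of $\one$ under finite \'etale maps. The Betti realization is fully faithful on such objects. This proves the rest.
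\end{proof}

For $q\colon Z\to X$ finite and surjective, with $Z$ integral and $X$ normal, the transfer $q_*\one\to\one$ is the unique morphism which is the sum on a general stalk. Pullback and transfer define the action of finite correspondences between normal varieties on $\hh(-)$. By (2) it respects composition, so $\mathbb A^1$-homotopic correspondences act in the same way.

For a partition $\mu=(1^{a_1}2^{a_2}\cdots)$ of $n$ of length $l(\mu)$, put $S^{(\mu)}=\prod_iS^{(a_i)}$. Let $\nu_\mu\colon S^{(\mu)}\to S^{(n)}$ be the finite map $(z_i)\mapsto\sum iz_i$, and let $\pi\colon S^{[n]}\to S^{(n)}$ be the Hilbert--Chow morphism.

\begin{lem}\label{lem:filtration}
The object $\pi_*\one$ has a finite increasing filtration with graded pieces $\kg_j(-j)[-2j]$, where
\[\kg_j\cong\bigoplus_{l(\mu)=n-j}\nu_{\mu*}\one.\]
\end{lem}
\begin{proof}
The reduced fibre of $\pi$ over any scheme point is a product of Weil restrictions of punctual Hilbert schemes. Punctual Hilbert schemes have affine pavings \cite{ES}. So the fibre is paved by affine spaces over finite extensions of the residue field. By spreading out and noetherian induction, $\pi_*\one$ is an iterated extension of objects $q_!\one(-j)[-2j]$. By Lemma~\ref{lem:elementary}(1), these can be reordered by increasing $j$. This gives a filtration with elementary $\kg_j$, whose Betti realizations are the sheaves $R^{2j}\pi_*R$.

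Let $l(\mu)=n-j$. Over a general point of $S^{(\mu)}$, the fibre of $\pi$ is irreducible of dimension $j$. Integration over it defines a morphism $\nu_\mu^*\kg_j\to\one$ on a dense open subset. It extends by Lemma~\ref{lem:elementary}(2), and we get a morphism $\kg_j\to\bigoplus\nu_{\mu*}\one$.

At a point $nx$, its Betti realization evaluates $H^{2j}(\pi^{-1}(nx),R)$ on the Nakajima classes $\mathfrak q_\mu({\rm pt})$. This group is free, of rank the number of such $\mu$, by \cite{ES}. The classes $\mathfrak q_\mu(1)/\prod_ii^{a_i}a_i!$ are integral by \cite{QW}, and they are dual to the $\mathfrak q_\mu({\rm pt})$ up to sign. So the map on this stalk is bijective. The other stalks are tensor products of such stalks. We conclude by Lemma~\ref{lem:elementary}(3).
\end{proof}

\subsection{Change of the surface}

\begin{lem}\label{lem:Y}
If $\hh(S)\cong\hh(S')$, then there is a smooth surface $Y\subset S\times S'$, finite over both factors, whose class is an isomorphism.
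\end{lem}
\begin{proof}
Let $\varphi$ be an integral cycle which is an isomorphism over $R$, and let $h$ be an ample class divisible by $p$. There is an integral K-class with $c_1=0$ and $c_2=\varphi$. After adding powers of $\ko(h)$, it becomes the class of a vector bundle $\kv$ of rank $k\geq2$ with $c_1(\kv)\in\ZZ h$ and $c_2(\kv)\in\varphi+\ZZ h^2$. Twisting by a power of $\ko(h)$, we may assume that sections of $\kv$ can be prescribed at any three points. The degeneracy locus $Y$ of $k-1$ general sections is a smooth surface of class $c_2(\kv)$.

We have $[Y]=\varphi\circ(1+p\,\psi\psi')$, where $\psi'$ maps to $\one\oplus\LL\oplus\LL^2$ and $\psi$ maps back. The endomorphism $1+p\,\psi'\psi$ of this Tate motive is invertible. Hence $1+p\,\psi\psi'$ and $[Y]$ are invertible.

Fix five ample curves in $S$, no three of them through one point. Any curve in $S$ meets their union $C$ in at least three points. Triples of distinct points in a fibre of $C\times S'\to S'$ form a family of dimension five, and each imposes six conditions on $Y$. So a general $Y$ is finite over $S'$, and by symmetry over $S$.
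\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Hilb}]
Take $Y$ as in Lemma~\ref{lem:Y}, with the finite maps $q\colon Y^{(n)}\to S^{(n)}$ and $q'\colon Y^{(n)}\to S'^{(n)}$. By proper base change and the smoothness of $S'^{[n]}$,
\[\Hom(q'_*q^*\pi_*\one,\pi'_*\one)=\CH_{2n}\bigl(S^{[n]}\times_{S^{(n)}}Y^{(n)}\times_{S'^{(n)}}S'^{[n]}\bigr).\]
Let $\zeta$ be the class of the component birational to $Y^{(n)}$. By Lemma~\ref{lem:elementary}(1), it respects the filtrations and induces morphisms $q'_*q^*\kg_j\to\kg'_j$. We claim that, in terms of Lemma~\ref{lem:filtration}, these are the sums over $\mu$ of the pullback to $Y^{(\mu)}$ followed by the transfer to $S'^{(\mu)}$.

By Lemma~\ref{lem:elementary}(2), we may check the component with target $\nu'_{\mu*}\one$ on the Betti stalk at a general point $\sum\mu_ix'_i$. The points of $Y$ over the $x'_i$ have distinct images in $S$, and both projections of $Y$ are \'etale at them. Let $y\in Y^{(n)}$ lie over $\sum\mu_ix'_i$. If the support of $y$ has more than $l(\mu)$ points, then $\pi^{-1}(q(y))$ has dimension less than $j$, and $y$ does not contribute. Otherwise $y=\sum\mu_iy_i$. Near such a point, $Y$ identifies the two Hilbert--Chow morphisms analytically, and $\zeta$ is the graph of this identification. This proves the claim.

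Taking direct images to the point, we obtain a filtered morphism $\hh(S^{[n]})\to\hh(S'^{[n]})$. Up to twist, its graded pieces are the maps $\hh(S^{(\mu)})\to\hh(S'^{(\mu)})$ given by the finite correspondences $Y^{(\mu)}$. It suffices to show that these are invertible.

Finite correspondences between smooth projective surfaces, modulo $\mathbb A^1$-homotopy, form the group $\CH^2$ of the product \cite[Thm.\ 7.1]{FrV}. So $Y$ has an inverse up to homotopy, with coefficients in $R$. Symmetric powers are functorial for finite correspondences with coefficients in $R$ between normal varieties \cite[Sec.\ 2.1]{Vo}, because an invariant finite correspondence from $X^a$ descends uniquely to $X^{(a)}$. They preserve homotopies, through the map $X^{(a)}\times\mathbb A^1\to(X\times\mathbb A^1)^{(a)}$. The correspondence $Y^{(\mu)}$ is a product of symmetric powers of $Y$, so it is a homotopy equivalence.
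\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
If $p\nmid\dv(v)$, combine Theorem~\ref{thm:main2} and Proposition~\ref{prop:Hilb}. For the converse, consider the index of the sum of the algebraic and transcendental parts in $H^2(M,R)$. It depends only on the Hodge structure, and hence only on $\hh(M)$. Inside $\widetilde H(S,R)$, it equals
\[[\,v^\perp+N_R:N_R\oplus T(S)_R\,].\]
As $v$ is primitive in a unimodular lattice, $\widetilde H(S,R)/(v^\perp+N_R)\cong R/\dv(v)$. For $S^{[n]}$ the divisibility is one. So the two indices agree only if $p\nmid\dv(v)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Consider the $k\in\ZZ[1/d]$ for which $k\cdot{\rm id}_{\hh(M)}$ factors through a finite sum of copies of $\hh(S^{[n]})$. They form an ideal. By Theorem~\ref{thm:main1} it lies in no maximal ideal, so it contains $1$. The other direction is the same.

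(2) For $p>n$, the transfer makes $\hh(S^{(\mu)})$ a direct summand of $\hh(S^{l(\mu)})$. The graded pieces of $\hh(S^{[n]})$ from Lemma~\ref{lem:filtration} are then Chow motives, so the filtration splits. Now argue as in (1).

(3) Torsion groups, and finitely generated groups, are determined up to isomorphism by their localizations at all primes.
\end{proof}

\begin{ex}[Fourier--Mukai partners]\label{ex:FM}
Let $S$ be a very general K3 surface of degree $12$. It has a fine two-dimensional moduli space $M\not\cong S$, again of degree $12$, see \cite{Og}. By Theorem~\ref{thm:main1}, their motives are isomorphic at every prime. An isomorphism over $\ZZ$ would give an isomorphism of Hodge structures $H^2(S,\ZZ)\cong H^2(M,\ZZ)$. The transcendental lattices are Hodge isometric and have only the Hodge automorphisms $\pm1$. So this isomorphism would be an isometry on the transcendental lattices, as well as on the N\'eron--Severi groups. This contradicts the Torelli theorem.
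\end{ex}

\begin{thebibliography}{99}\small
\bibitem{AHLH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem{Ay} J.~Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem{BM1} A.~Bayer, E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem{BM2} A.~Bayer, E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing}, Invent. Math. 198 (2014).
\bibitem{Br} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem{Bu} T.-H.~B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).
\bibitem{dCM} M.~de Cataldo, L.~Migliorini, \emph{The Chow groups and the motive of the Hilbert scheme of points on a surface}, J. Algebra 251 (2002).
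\bibitem{CKL} H.-L.~Chang, Y.-H.~Kiem, J.~Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).
\bibitem{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Integral mixed motives in equal characteristic}, Doc. Math., Extra Vol. (2015).
\bibitem{ES} G.~Ellingsrud, S.~A.~Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).
\bibitem{FFZ} S.~Floccari, L.~Fu, Z.~Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. 23 (2021).
\bibitem{FrV} E.~Friedlander, V.~Voevodsky, \emph{Bivariant cycle cohomology}, in: Ann. of Math. Stud. 143 (2000).
\bibitem{FuV} L.~Fu, C.~Vial, \emph{A motivic global Torelli theorem for isogenous K3 surfaces}, Adv. Math. 383 (2021).
\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GHS} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
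\bibitem{HL} D.~Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem{Hu} D.~Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment. Math. Helv. 94 (2019).
\bibitem{HM} D.~Huybrechts, D.~Mattei, \emph{The special Brauer group and twisted Picard varieties}, preprint (2023).
\bibitem{HS} D.~Huybrechts, P.~Stellari, \emph{Equivalences of twisted K3 surfaces}, Math. Ann. 332 (2005).
\bibitem{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem{MZ} A.~Marian, X.~Zhao, \emph{On the group of zero-cycles of holomorphic symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem{Ma2} E.~Markman, \emph{Brill--Noether duality for moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 10 (2001).
\bibitem{Ma1} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
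\bibitem{MSY} D.~Maulik, J.~Shen, Q.~Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\bibitem{Mo} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem{NTT} H.~Nuer, T.~Tajakka, S.~Tirabassi, \emph{Projectivity of Bridgeland moduli spaces on twisted varieties}, arXiv:2612.35369.
\bibitem{Ob} G.~Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces}, SIGMA 18 (2022).
\bibitem{Og} K.~Oguiso, \emph{K3 surfaces via almost-primes}, Math. Res. Lett. 9 (2002).
\bibitem{QW} Z.~Qin, W.~Wang, \emph{Integral operators and integral cohomology classes of Hilbert schemes}, Math. Ann. 331 (2005).
\bibitem{STV} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
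\bibitem{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Tho} R.~P.~Thomas, \emph{Refined sheaf counting on local K3 surfaces}, arXiv:2403.12741.
\bibitem{To} B.~Totaro, \emph{The integral cohomology of the Hilbert scheme of points on a surface}, Forum Math. Sigma 8 (2020).
\bibitem{Vi} C.~Vial, \emph{On the birational motive of hyper-K\"ahler varieties}, J. Math. Pures Appl. 163 (2022).
\bibitem{Vo} V.~Voevodsky, \emph{Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010).
\bibitem{Yo} K.~Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. 45 (2006).
\end{thebibliography}
\end{document}
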